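\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\title{Self-similar decay for ballistic annihilation and its Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study balls which move along straight lines in $\R^d$ and disappear in pairs when they touch. Their velocities have a continuous isotropic distribution. For the associated Boltzmann equation, we prove the scaling hypothesis of Ben-Naim, Redner and Leyvraz in every dimension: the behavior of the datum at zero velocity selects a unique self-similar profile, which attracts the solution and fixes the decay exponent of the density. We then show that for $d\ge4$ the particle system itself has this profile and this exponent. No Boltzmann--Grad limit is taken, and the initial density is arbitrary. This confirms, in these dimensions, a prediction of Piasecki, Trizac and Droz.
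\end{abstract}

\section{Introduction}

Our subject is the large time behavior of ballistic annihilation. In this model, identical balls are given random positions and velocities, move freely, and are removed in pairs when they collide. The only randomness is in the initial state. One would like to know how fast the density decays and how the velocities of the survivors are distributed. Fast particles collide more often than slow ones, so the gas cools as it thins out, and dimensional analysis does not determine the decay exponent.

The model goes back to Elskens and Frisch \cite{EF}. For continuous velocity distributions, the accepted answer rests on two assertions. The first is the scaling hypothesis of Ben-Naim, Redner and Leyvraz \cite{BRL}: solutions of the Boltzmann equation without gain term become self-similar, with a density of order $t^{-\xi}$ and a typical speed of order $t^{\xi-1}$. The exponent $\xi$ should depend only on the dimension and on the behavior of the datum near zero velocity. Assuming this, Krapivsky and Sire \cite{KS} and Trizac \cite{Tr} computed approximations of $\xi$. For data which are positive and continuous at the origin, it is about $0.77$, $0.87$ and $0.91$ for $d=1,2,3$. The second assertion is that for $d>1$ the Boltzmann equation becomes exact at large times, so that $\xi$ is the exponent of the particle system. Piasecki, Trizac and Droz \cite{PTD} obtained this from a scaling ansatz for the hierarchy of correlation functions and supported it by simulations.

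We prove the first assertion in every dimension (Theorem \ref{thm_kin}). The proof uses a comparison principle. In a suitable time variable, the radial derivative of the accumulated collision frequency obeys an order preserving equation. This gives the existence, uniqueness and attraction of the profile, in a form which tolerates errors.

We prove the second assertion for $d\ge4$ (Theorem \ref{thm_part}). The initial state is a Poisson process of any intensity, with bounded speeds and a velocity density which is Lipschitz and positive at the origin. We obtain the decay law $At^{-\xi}$ and the limiting velocity profile. Our argument does not cover the particle system in dimensions $2$ and $3$.

Since the density is arbitrary, the early evolution need not be close to any solution of the Boltzmann equation, and there is no small parameter with which to start an induction. Two exact facts replace it. First, adding one particle changes the set of survivors by exactly one particle at all times. This bounds the correlation between a given survivor and the particles about to hit it. Second, comparison with an indestructible particle bounds the survival probability from below. Together they show that early correlations affect the constant $A$, but neither the exponent nor the profile.

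Some remarks on related work are in order. The closest result on the particle system is due to Matthies and Theil \cite{MT}, who derived the gainless Boltzmann equation in the Boltzmann--Grad limit on every bounded time interval. For elastic collisions, the corresponding theorems are those of Lanford \cite{La} and of Deng, Hani and Ma \cite{DHM}. Such results do not determine the behavior as $t\to\infty$ at fixed density. A stochastic model of annihilation is treated in \cite{LNP}, and the three-speed model on the line in \cite{HST}. For the kinetic equation in which a collision is annihilating with small probability and elastic otherwise, self-similarity was established by Alonso, Bagland and Lods \cite{ABL,BL1,BL2}. Their analysis is a perturbation of the elastic case and does not reach pure annihilation.

Several of our tools have antecedents. Van den Berg and Kesten \cite{BK} used variance bounds to justify a rate equation for coalescing random walks in high dimension. The propagation of a single change along an alternating path is familiar for greedy matchings \cite{KVV}, as is the averaging of influences \cite{YYI}. We construct the dynamics by descending chains, as in \cite{HM}, and our fixed point argument is a variant of Thompson's \cite{Th}.

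Section \ref{sec_model} defines the particle system and its kinetic equation. Section \ref{sec_kin} treats the scaling hypothesis, and Section \ref{sec_part} the particle system. Section \ref{sec_conc} lists the questions left open.

\section{The model}\label{sec_model}

\subsection{The particle system}

Whenever we consider particles, we assume that
\begin{equation}\label{A}
\begin{array}{c}
f_0\ge0\text{ is radial, Lipschitz on the closed unit ball, zero outside it,}\\
\text{and } f_0(0)>0.
\end{array}
\end{equation}
The size of $f_0$ is arbitrary. Let $\varpi$ be the volume of the unit ball of $\R^{d-1}$. The initial state $\omega$ is a Poisson process of points $z=(x,v)$ with intensity
$$\mu(dz)=\varpi^{-1}f_0(v)\,dx\,dv .$$
We identify $z$ with the line $z(t)=x+tv$ and say that it starts at $x$. The balls have diameter $1$. The {\em contact time} $\vartheta(z,z')\in(0,\infty]$ is the time at which $|z(t)-z'(t)|$ decreases through $1$. In particular, two balls which overlap initially ignore each other. Each particle dies at its first contact with a particle which has not died earlier.

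Fix $z=(x,v)$ with $|v|\le1$. A line $z'$ which meets $z$ is determined by the contact time $t$, its velocity $w$, and the unit vector $e=z'(t)-z(t)$. In these variables,
\begin{equation}\label{pi}
\mu(dz')=\pi_{z,t}(dz')\,dt,\qquad \pi_{z,t}(dz')=\varpi^{-1}\big((v-w)\cdot e\big)_+\,f_0(w)\,de\,dw .
\end{equation}
The $w$-marginal of $\pi_{z,t}$ is $|v-w|f_0(w)\,dw$. Its mass is at most $C_0=2\int f_0$.

A {\em chain} is a sequence of distinct particles $z_0,\dots,z_k$ whose contact times $\vartheta(z_{i-1},z_i)$ are monotone in $i$. Consider the increasing chains with $k$ contacts, all in a given interval of length $h$, whose member of a prescribed rank lies in a set $S$. By the Mecke formula \cite[Chapter 4]{LP}, their expected number is at most
\begin{equation}\label{chain}
\mu(S)\,(C_0h)^k/k!\,.
\end{equation}
For chains issued from a fixed line, the same holds without the factor $\mu(S)$. Hence, almost surely, all finite contact times are distinct and no infinite chain fits in a bounded time interval. The fate of a particle up to time $t$ is decided by the finitely many particles reached from it along decreasing chains in $[0,t]$. The death times therefore exist and are unique.

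\subsection{The kinetic equation}

For $z\notin\omega$, let $\zeta(z,\omega)$ be the death time of $z$ in $\omega\cup\{z\}$. It is the first time at which $z$ touches a particle that is alive in $\omega$. We shall often use that {\em adding $z$ does not affect the other particles before time $\zeta(z,\omega)$}. Put
$$A_t(z)={\bf 1}_{\{\zeta(z,\omega)>t\}},\qquad u_t(v)=\E A_t(z),\qquad f_t=f_0u_t .$$
The function $u_t$ is radial, and the survivors at time $t$ have intensity $\varpi^{-1}f_t(v)\,dx\,dv$.

To any family $f_t$ of radial densities we associate
$$n_t=\int f_t,\qquad m_t=\int|w|f_t(w)\,dw,\qquad \nu_t(v)=\int|v-w|f_t(w)\,dw,$$
and their time integrals
$$\tau_t=\int_0^tn_s\,ds,\quad \sigma_t=\int_0^tm_s\,ds,\quad U_t=\int_0^t\nu_s\,ds,\quad W_t=U_t-\sigma_t .$$
The function $\nu_t$ is radial and convex, and
\begin{equation}\label{elem}
\max(m_t,|v|n_t)\le\nu_t(v)\le m_t+|v|n_t,\qquad \int\nu_tf_t\ge c_d\,n_tm_t,
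\end{equation}
with $c_d=\sqrt{2d/(d+1)}$. To see the last bound, let $e,e'$ be independent uniform unit vectors. The function $\E|\rho e-\rho'e'|$ is convex and symmetric in $(\rho,\rho')$, so it is at least $\frac12(\rho+\rho')\E|e-e'|$. The second and fourth moments of $|e-e'|$ are $2$ and $4+4/d$, and H\"older's inequality gives $\E|e-e'|\ge c_d$.

For $s\le t$ and a set $B$ of velocities, define
$$\Lambda^B_{s,t}(z)=\int{\bf 1}_B(w)A_s(z')\,\pi_{z,t}(dz'),\qquad \nu_s^B(v)=\int_B|v-w|f_s(w)\,dw .$$
Then $\E\Lambda^B_{s,t}(z)=\nu^B_s(v)$. We omit $B$ when $B=\R^d$.

\begin{proposition}\label{prop_rate}
We have $\partial_tu_t(v)=-\E\big[A_t(z)\Lambda_{t,t}(z)\big]$.
\end{proposition}

\pf In $\omega\cup\{z,z'\}$, the particles $z$ and $z'$ annihilate each other exactly when $\zeta(z,\omega)$ and $\zeta(z',\omega)$ both exceed $\vartheta(z,z')$. Sum over the partner of $z$ with the Mecke formula and use (\ref{pi}). \eop

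Replacing this expectation by a product of expectations gives the Boltzmann equation
\begin{equation}\label{B}
\partial_tf_t=-\nu_tf_t,\qquad\text{that is,}\qquad f_t=f_0\,e^{-\sigma_t-W_t}.
\end{equation}

\section{The scaling hypothesis}\label{sec_kin}

\subsection{Statement}

In this section $d\ge1$ is arbitrary and (\ref{A}) is not assumed.

\begin{theorem}\label{thm_kin}
For every $D>0$ there is a radial probability density $M_D$ on $\R^d$ with the following property. Put
$$\kappa=D+\int|v|M_D(v)\,dv,\qquad \xi=\frac{\kappa}{\kappa+1}.$$
Let $f_t$ be a nonnegative radial solution of (\ref{B}) with $\int(1+|v|)f_0<\infty$ and
\begin{equation}\label{datum}
\int_{|v|\le\rho}f_0=c_0\rho^D(1+\varepsilon(\rho)),\qquad c_0>0,\quad \lim_{\rho\to0}\varepsilon(\rho)=0 .
\end{equation}

\noindent(a) The law of $\tau_tv$ under $f_t/n_t$ converges weakly to $M_D$, together with its first absolute moment. Moreover $n_t=t^{-\xi+o(1)}$ and $\tau_t=t^{1-\xi+o(1)}$.

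\noindent(b) If $\varepsilon(\rho)=O(\rho^\alpha)$ for some $\alpha>0$, then $t^{\xi}n_t$ and $t^{\xi-1}\tau_t$ have finite positive limits.
\end{theorem}

A datum which behaves like $|v|^{D-d}$ at the origin satisfies (\ref{datum}).

We first describe the monotone structure. We regard $W$ as a function of $\rho=|v|$, write $W'$ for its right derivative, and use $\tau$ as the time variable. Let $P_\tau$ be the distribution function of $|v|$ under $f_t/n_t$. The right derivative of the convex function $x\mapsto\E|xe-e'|$ increases from $0$ to $1$ on $[0,\infty)$. It is thus the distribution function of a positive random variable $Y$. By homogeneity,
\begin{equation}\label{Wdot}
\partial_\tau W'_\tau={\mathcal K}P_\tau,\qquad\text{where}\quad({\mathcal K}P)(\rho)=\E P(\rho/Y).
\end{equation}
This identity uses only the definition of $W$, and not equation (\ref{B}).

For a nonzero, nondecreasing convex function $W$ with $W(0)=0$, put
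$$P^W(\rho)=\int_0^\rho x^{D-1}e^{-W(x)}dx\Big/\int_0^\infty x^{D-1}e^{-W(x)}dx .$$
If $W_1'\le W_2'$, the likelihood ratio is monotone and $P^{W_1}\le P^{W_2}$. Also, $P^W(\rho)/\rho^D$ is nonincreasing, and $P^W$ lies between two positive multiples of $\min(1,\rho^D)$.

\subsection{The profile}

For a nonzero nondecreasing function $\varphi\ge0$ on $(0,\infty)$, let $\Phi(x)=\int_0^x\varphi$ and
$$({\mathcal T}\varphi)(x)=\int_0^1({\mathcal K}P^\Phi)(ax)\,da .$$

\begin{lemma}\label{lem_profile}
The map ${\mathcal T}$ has exactly one fixed point.
\end{lemma}

\pf The map preserves order and sends $\lambda\varphi(\lambda\,\cdot)$ to $({\mathcal T}\varphi)(\lambda\,\cdot)$. Each image is continuous and nondecreasing with values in $(0,1]$, and its quotient by $x^D$ is nonincreasing. Hence, for $\lambda\ge1$ and $\lambda'=\lambda^{D/(D+1)}$,
\begin{equation}\label{contr}
\varphi_1\le\lambda\varphi_2(\lambda\,\cdot)\quad\Longrightarrow\quad
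{\mathcal T}\varphi_1\le({\mathcal T}\varphi_2)(\lambda\,\cdot)\le\lambda'({\mathcal T}\varphi_2)(\lambda'\,\cdot).
\end{equation}
The ratio of any two images is bounded, so two images satisfy the left side of (\ref{contr}) for some $\lambda$. Iterating (\ref{contr}) gives uniqueness.

The sequence $\varphi_j={\mathcal T}^j1$ decreases to a limit $\varphi$. By (\ref{contr}), $\varphi_j\le\lambda_j\varphi_{j+1}(\lambda_j\,\cdot)$ for $j\ge1$, with $L=\prod\lambda_j<\infty$. Thus $\varphi_1\le L\varphi(L\,\cdot)$ and $\varphi\ne0$. Dominated convergence gives ${\mathcal T}\varphi=\varphi$. \eop

From now on $\varphi$ is this fixed point, and $M_D$ is the probability density proportional to $|v|^{D-d}e^{-\Phi(|v|)}$. With $g={\mathcal K}P^\Phi$, the fixed point equation reads
\begin{equation}\label{psi}
\psi_\theta(\rho):=\theta\varphi(\theta\rho)=\int_0^\theta g(a\rho)\,da .
\end{equation}
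The function $g$ is nondecreasing, and $g(x)/x^D$ is nonincreasing.

\subsection{Convergence to the profile}

The next criterion does not assume (\ref{B}). We shall also apply it to the particle system.

\begin{proposition}\label{prop_crit}
Let $f_t$ be nonzero radial densities with finite first moment, nonincreasing in $t$. Assume $\int_{|v|\le\rho}f_0\le C\rho^D$ and $\tau_t\to\infty$. Suppose there are $c>0$ and a bounded function $\delta(\tau)\downarrow0$ such that, for large $t$,
\begin{equation}\label{hyp}
\left|\frac{e^{\sigma_t}\int_{|v|\le\rho}|v|^jf_t(v)\,dv}{c\int_0^\rho x^{D-1+j}e^{-W_t(x)}dx}-1\right|\le\delta(\tau_t)
\end{equation}
for $j=0$ and all $\rho\in(0,\infty]$, and for $j=1$ and $\rho=\infty$. Then, for large $\tau$,
\begin{equation}\label{sandwich}
\psi_{\theta_-}\le W_\tau'\le\psi_{\theta_+}\qquad\text{with}\quad\theta_\pm=\tau+O\Big(1+\int_0^\tau\delta\Big),
\end{equation}
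and the conclusion of Theorem \ref{thm_kin}(a) holds. If $\delta(\tau)=O(\tau^{-\alpha})$ for some $\alpha>0$, the conclusion of Theorem \ref{thm_kin}(b) holds.
\end{proposition}

\pf Choose $\tau_0$ such that $|P_\tau/P^{W_\tau}-1|\le3\delta(\tau)\le\frac12$ for $\tau\ge\tau_0$. Define the nondecreasing functions
$$\theta_+(\tau)=\inf\{\theta:W_\tau'\le\psi_\theta\},\qquad\theta_-(\tau)=\sup\{\theta:W_\tau'\ge\psi_\theta\}.$$
Locally uniformly in $\tau$ we have $P_\tau\le C\min(1,\rho^D)$, and so $\partial_\tau W'_\tau\le Cg$. Also $\partial_\theta\psi_\theta\ge\min(1,\theta^D)g$. Therefore $\theta_+$ is finite and locally Lipschitz on $[\tau_0,\infty)$. For $\tau\ge\tau_0$ we have $P_\tau\ge\frac12P^{W_{\tau_0}}$. Hence $W'_{\tau_0+1}$ dominates a positive multiple of $g$, and $\theta_-(\tau_0+1)>0$.

Let $\tau_0+1\le\tau<\tau'$. By (\ref{Wdot}) and the monotonicity of $P^W$,
$$g\big(\theta_-(\tau)\rho\big)\int_\tau^{\tau'}(1-3\delta)\ \le\ W'_{\tau'}(\rho)-W'_\tau(\rho)\ \le\ g\big(\theta_+(\tau')\rho\big)\int_\tau^{\tau'}(1+3\delta).$$
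Compare this with (\ref{psi}), using $1\le g(\theta'\rho)/g(\theta\rho)\le(\theta'/\theta)^D$ for $\theta\le\theta'$. As $\tau'-\tau\to0$ we obtain, locally uniformly,
\begin{align*}
\theta_+(\tau')-\theta_+(\tau)&\le\big(1+O(\tau'-\tau)\big)\int_\tau^{\tau'}(1+3\delta),\\
\theta_-(\tau')-\theta_-(\tau)&\ge\big(1-O(\tau'-\tau)\big)\int_\tau^{\tau'}(1-3\delta).
\end{align*}
Summing over fine partitions and using $\theta_-\le\theta_+$ gives (\ref{sandwich}).

It follows that $P_\tau(\rho/\tau)\to P^\Phi(\rho)$. Put $\delta_*=\tau^{-1}(1+\int_0^\tau\delta)$, which is at least $\delta(\tau)$ and tends to $0$. Inserting $\Phi(\theta_-\rho)\le W_\tau(\rho)\le\Phi(\theta_+\rho)$ in (\ref{hyp}) yields, for some $c'>0$,
$$n=c'e^{-\sigma}\tau^{-D}\big(1+O(\delta_*)\big),\qquad\frac{d\sigma}{d\tau}=\frac mn=\frac{\kappa-D}{\tau}\big(1+O(\delta_*)\big).$$
The second relation is the convergence of the first moment. Together they give $n=\tau^{-\kappa+o(1)}$. If $\delta$ decays like a power, so does $\delta_*$, and then $\tau^\kappa n$ has a finite positive limit. We conclude by integrating $dt=d\tau/n$. \eop

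\noindent{\bf Proof of Theorem \ref{thm_kin}:} Since $e^{-W_t}$ is nonincreasing in $|v|$, we have $P_\tau\ge P_0$. In particular $\sigma_t\le\tau_tm_0/n_0$. If $\tau_t$ were bounded, $n_t$ would be bounded below by (\ref{B}), which is absurd. So $\tau_t\to\infty$.

It remains to check (\ref{hyp}), with $c=c_0D$. Let $F(\rho)$ denote the left side of (\ref{datum}), and let $\bar\varepsilon(\rho)=\sup_{x\le\rho}|\varepsilon(x)|$, a bounded function. Let $R$ be a random variable with $\Prob(R>x)=e^{-W_t(x)}$. For $j=0$, the quotient in (\ref{hyp}) is $\E F(R\wedge\rho)/\big(c_0\E(R\wedge\rho)^D\big)$. Its distance from $1$ is at most
\begin{equation}\label{tilt}
\frac{\E[(R\wedge\rho)^D\,\bar\varepsilon(R)]}{\E(R\wedge\rho)^D}\le\frac{\E[R^D\,\bar\varepsilon(R)]}{\E R^D}=\E\,\bar\varepsilon(\widehat R).
\end{equation}
Here $\widehat R$ has the law of $R$ tilted by $R^D$. The inequality holds because $(R\wedge\rho)/R$ is nonincreasing in $R$ and $\bar\varepsilon$ is nondecreasing.

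If $\Theta$ is independent and uniform on $(0,1)$, then $\widehat R\,\Theta^{1/D}$ has distribution function $P^{W_t}$. Since $W_t'\ge\tau_t{\mathcal K}P_0$ and ${\mathcal K}P_0>0$ on $(0,\infty)$, this law tends to the point mass at $0$. Thus (\ref{tilt}) tends to $0$. The case $j=1$ is the same argument for $|v|f_0$, with $D+1$ in place of $D$. Proposition \ref{prop_crit} now gives (a).

Under the assumption of (b), the lower bound in (\ref{sandwich}) gives $\E\widehat R^\alpha=O(\tau^{-\alpha})$ for both values of $j$. A second application of the proposition gives (b). \eop

\begin{remark}
Let $V,V'$ be independent with density $M_D$. Integration by parts gives $D=\E[|V|\varphi(|V|)]$, and (\ref{psi}) gives $x\varphi(x)=\E|xe-V|-\E|V|$. Therefore $\kappa=\E|V-V'|$. By the triangle inequality and (\ref{elem}), $\kappa>2D$, and $\kappa\le Dc_d/(c_d-1)$ for $d\ge2$.
\end{remark}

\section{Decay of the particle system}\label{sec_part}

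\subsection{Statement}

\begin{theorem}\label{thm_part}
Let $d\ge4$, assume (\ref{A}), and let $f_t=f_0u_t$ describe the survivors of the particle system. Let $M_d$ and $\xi$ be as in Theorem \ref{thm_kin} with $D=d$. Then $t^\xi n_t$ and $t^{\xi-1}\tau_t$ have finite positive limits. The law of $\tau_tv$ under $f_t/n_t$ converges weakly to $M_d$, together with its first absolute moment. Moreover,
\begin{equation}\label{exact}
\|\partial_tf_t+\nu_tf_t\|_{L^1}=o\big(\|\nu_tf_t\|_{L^1}\big)\qquad\text{as }t\to\infty .
\end{equation}
\end{theorem}

The last survivors come from a vanishing neighborhood of $v=0$. An error bound in $L^1$ is therefore not enough to identify $\xi$, and we must control $u_t(v)$ pointwise. The quantity $\Lambda_{t,t}(z)$ in Proposition \ref{prop_rate} is sensitive to a single particle near $z(t)$. We shall replace it by $\Lambda_{s,t}(z)$, where $t-s$ is large but small compared with $t$.

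Below, constants depend on $d$ and $f_0$, and all velocities satisfy $|v|\le1$. We write $O(t^{-\infty})$ for a quantity which decays faster than every power of $t$.

\subsection{The effect of one particle}

Put $D_yF(\omega)=F(\omega\cup\{y\})-F(\omega)$ and
$$I_t(v)=\E\int|D_yA_t(z)|\,\mu(dy).$$

\begin{lemma}\label{lem_one}
At each time $t$, the sets of living particles in $\omega$ and in $\omega\cup\{y\}$ differ by exactly one particle $y_t$. The successive values of $y_t$ form an increasing chain issued from $y$. Moreover,
\begin{equation}\label{infl}
\int f_0\,(u_t+I_t)=\int f_0,\qquad I_t(v)\le C_0t .
\end{equation}
\end{lemma}

\pf Start from $y_0=y$. The particle $y_t$ is alive in only one system. When it touches a particle alive in both, the two annihilate in that system. The second particle survives in the other system and becomes the new $y_t$. This rule defines a chain with finitely many steps in bounded time. Changing the death times of $\omega$ along it produces death times which obey the annihilation rule for $\omega\cup\{y\}$. By uniqueness, they are the true ones.

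We have $y_t=y$ exactly when $A_t(y)=1$. For the configuration $\omega\cup\{z'\}$, we have $y_t=z'$ exactly when $D_yA_t(z')\ne0$. By the Mecke formula, the mean image of $\mu$ under $y\mapsto y_t$ is therefore $(u_t+I_t)\mu$. A transport which is invariant in law under translations preserves the mean mass per unit volume. This is the identity in (\ref{infl}).

If $D_yA_t(z)\ne0$, then $z$ touches $y_{t'}$ at some time $t'\le t$. The same application of the Mecke formula gives
$$I_t(v)\le\int_0^t\!\!\int|v-w|\,(u_{t'}+I_{t'})(w)f_0(w)\,dw\,dt'\le C_0t .$$
\eop

We use the covariance identity for Poisson processes \cite[Chapter 20]{LP}. If $F,G$ are square integrable and $\E\int(|D_yF|^2+|D_yG|^2)\,\mu(dy)<\infty$, then
\begin{equation}\label{cov}
{\rm Cov}(F,G)=\int_0^1\E\int D_yF(\omega)\,D_yG(\omega^p)\,\mu(dy)\,dp .
\end{equation}
Here $\omega^p$ is obtained by keeping each point of $\omega$ with probability $p$ and adding an independent Poisson process of intensity $(1-p)\mu$. It has the law of $\omega$. In particular ${\rm Var}\,F\le\E\int|D_yF|^2\mu(dy)$.

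\begin{lemma}\label{lem_haz}
Let $t$ be large, $\sqrt t\le r\le t$, and $\Lambda=\Lambda^B_{t-r,t}(z)$. The following hold uniformly in $z$, $r$ and $B$.

\noindent(i) Outside an event of probability $O(t^{-\infty})$, we have $|D_yZ|\le Cr^{1-d}$ for $Z=\Lambda$ and every $y$, and $D_y\Lambda=0$ unless $y$ starts within $Ct$ of $z(t)$. The same then holds for all subconfigurations of $\omega$.

\noindent(ii) For $t'\le t$, $\ |{\rm Cov}(A_{t'}(z),\Lambda)|\le Cr^{1-d}I_{t'}(v)+O(t^{-\infty})$.

\noindent(iii) For every $p<\infty$, $\ \|\Lambda-\E\Lambda\|_{L^p}\le C_p\,t^{d/2}r^{1-d}$.
\end{lemma}

\pf Cover $[0,t]$ by the intervals $J_j=[t-(j+1)r,t-jr]$, $j\ge0$. Let ${\mathcal G}$ be the event that no chain with at least $Kr$ contacts, all in one $J_j$, contains a particle starting within $t^2$ of $z(t)$. This property passes to subconfigurations. By (\ref{chain}), $\Prob({\mathcal G}^c)\le t^Ce^{-r}$ for a large constant $K$.

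Let $\Gamma(t')$ be the position of $y_{t'}$ at time $t'$. This path moves at speed at most $1$ and jumps by $1$ at each contact. A line $z'$ contributes to $D_y\Lambda$ only if it comes within distance $1$ of $\Gamma$ before time $t-r$. In that case $\Gamma$ visits the ball of radius $t+2$ about $z(t)$. Starting from such a visit, apply the definition of ${\mathcal G}$ to successive intervals, forwards and backwards. We find that $\Gamma$ makes at most $Kr+2$ jumps in each $J_j$ and stays within $Ct$ of $z(t)$.

Over $J_j$, the graph of $\Gamma$ is thus covered by $Cr$ unit cubes of space-time. Fix $e$ in (\ref{pi}) and $j\ge1$. The velocities $w$ for which $z(t)+e-(t-t')w$ passes within distance $1$ of a given cube lie in a ball of radius $C/(jr)$. Since $f_0$ is bounded,
$$|D_y\Lambda|\le\sum_{j\ge1}Cr\,(jr)^{-d}\le Cr^{1-d}.$$
This proves (i).

The event ${\mathcal G}^c$ contributes $O(t^{-\infty})$ to all the integrals below. Indeed, $\Lambda\le C_0$. Moreover, $D_y\Lambda$ and $D_yA_{t'}(z)$ vanish outside a set of $\mu$-measure $C(t+L)^d$, where $L$ is the greatest length of a chain in $[0,t]$ containing a particle that starts within $2t+2$ of $z(t)$. By (\ref{chain}), the moments of $L$ grow polynomially in $t$, and we can apply the Cauchy--Schwarz inequality. Assertion (ii) now follows from (\ref{cov}) and (i).

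For (iii), put $F=\Lambda-\E\Lambda$ and $\beta=Ct^{d/2}r^{1-d}$. The variance bound and (i) give
$$\E F^{2k}\le(\E F^k)^2+k^2\beta^2\,\E(|F|+\beta)^{2k-2}+O(t^{-\infty}).$$
Induction over $k=1,2,4,\dots$ yields $\|F\|_{L^{2k}}\le C_k\beta$. \eop

\subsection{A priori estimates}

\begin{lemma}\label{lem_low}
There are $c,C>0$ such that, for all $t\ge1$,
\begin{equation}\label{low}
u_t(v)\ge c\,e^{-\frac98U_t(v)},\qquad|u_t(v)-u_t(0)|\le C|v|t^d+e^{-t}.
\end{equation}
\end{lemma}

\pf Fix $z$ and $t$. Run a modified dynamics in which $z$ is indestructible and removes every living particle that it touches up to time $t$. Let $X\subset\omega$ be the finite set of particles so removed, and put $\omega^-=\omega\setminus X$. The particles of $X$ annihilate with no other particle. Hence, up to time $t$, the particles of $\omega^-$ have the same fate in the modified dynamics as in the true dynamics of $\omega^-$. It follows that $\zeta(z,\omega^-)>t$ and $X\subset{\mathcal C}(\omega^-)$, where
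$${\mathcal C}(\omega)=\{y:\ \vartheta(z,y)\le t,\ \zeta(y,\omega)\ge\vartheta(z,y)\}.$$
We bound the contribution of $X$ by the sum over all finite subsets of $\omega$ with these two properties. For any $\Psi\ge0$, the multivariate Mecke formula gives
$$\E\Psi(\omega^-)\le\E\Big[\Psi(\omega)A_t(z)\sum_{k\ge0}\frac{\mu({\mathcal C}(\omega))^k}{k!}\Big].$$
Take $\Psi=e^{-\mu({\mathcal C})}$ and apply Jensen's inequality. This gives
$$u_t(v)\ge\exp\big(-\E\mu({\mathcal C}(\omega^-))\big)\ge\exp\Big(-\int_0^t\E\Lambda_{8t'/9,\,t'}(z;\omega^-)\,dt'\Big).$$

Now restore the particles of $X$ one at a time and use Lemma \ref{lem_haz}(i). At time $t'$, only those starting within $Ct'$ of $z(0)$ matter. A line starting at distance $\rho$ from $z(0)$ meets $z$ only if its velocity lies in a set of measure $C\rho^{1-d}$. So there are on average at most $Ct'$ relevant particles. For large $t'$ we obtain
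$$\E\Lambda_{8t'/9,\,t'}(z;\omega^-)\le\nu_{8t'/9}(v)+C(t')^{2-d}.$$
The last term is integrable at infinity because $d\ge4$, and $\Lambda\le C_0$ for bounded $t'$. The first inequality follows.

By a Galilean change of variables, $u_t(v)$ is the survival probability of the line $(0,0)$ for the datum $f_0(\cdot+v)$. Couple the Poisson processes with data $f_0$ and $f_0(\cdot+v)$ through their common part. By (\ref{A}), their symmetric difference has spatial density at most $C|v|$. Apply (\ref{chain}) to their union. Except with probability $e^{-t}$, all particles reached from $(0,0)$ by decreasing chains in $[0,t]$ start within $Ct$ of the origin. The two processes agree there except with probability $C|v|t^d$. \eop

From now on we fix $\eta=1/100$, and $s$ always stands for
$$s=s(t)=t-t^{1-\eta}.$$
Lemmas \ref{lem_one} and \ref{lem_haz}(ii) provide functions ${\mathcal E}_t(v)\ge t^{-10}$ with
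\begin{equation}\label{err}
\sup_v{\mathcal E}_t\le Ct^{-2+3\eta},\qquad\int f_0\,{\mathcal E}_t\le Ct^{-3+3\eta},
\end{equation}
which bound the absolute covariance of $\Lambda^B_{s,t}(z)$ with both $A_t(z)$ and $A_s(z)$, for every $B$. Since $\Lambda_{t,t}\le\Lambda_{s,t}$, Proposition \ref{prop_rate} gives
\begin{equation}\label{odelow}
\partial_tu_t\ge-\nu_su_t-{\mathcal E}_t .
\end{equation}

We also record a simple bound for delays. Suppose that $a\ge0$ is nonincreasing and $a(t')\le C(t')^{-1+\eta/4}$ on $[T/2,t]$, with $T$ large. Then
\begin{equation}\label{delay}
\int_T^t\big(a(s(t'))-a(t')\big)\,dt'\le CT^{-3\eta/4}.
\end{equation}
Indeed, the part over $[L,2L]$ telescopes to at most $(2L)^{1-\eta}a(L/2)$.

\begin{lemma}\label{lem_apriori}
We have $\tau_t\to\infty$ and, for large $t$,
$$m_t\le\frac{C\log t}{t},\qquad\tau_t^{d+1}\le Ct\log^dt,\qquad e^{\sigma_t}\le C\min\big(t^{4/5},\tau_t^{8d}\big).$$
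\end{lemma}

\pf Since $(A_s-A_t)(z)\,(A_s-A_t)(z')\ge0$,
$$A_t(z)A_t(z')\ge A_t(z)A_s(z')+A_s(z)A_t(z')-A_s(z)A_s(z').$$
Take expectations and integrate against $\pi_{z,t}(dz')f_0(v)\,dv$. By translation invariance and the symmetry $(v,w,e)\mapsto(w,v,-e)$, the first two terms on the right have the same integral. With (\ref{err}) we get
\begin{align}
-\dot n_t&\ge2\int\nu_sf_t-\int\nu_sf_s-Ct^{-3+3\eta}\nonumber\\
&\ge\int\nu_tf_t-2(n_s-n_t)(m_s-m_t)-Ct^{-3+3\eta}.\label{mass}
\end{align}
By (\ref{elem}), $\int\nu_tf_t\ge\frac54n_tm_t$.

Suppose that $m_t\ge1/t$. Then $n$ and $m$ are monotone with values in $[1/t,C]$ on $[0,t]$, so their logarithms vary by $O(\log t)$. By averaging, there is a time $t'\in[t/2,t]$ at which $-\dot n/n\le Ct^{-1}\log t$, and at which $n_{s(t')}/n_{t'}$ and $m_{s(t')}/m_{t'}$ are both $1+O(t^{-\eta}\log t)$. Dividing (\ref{mass}) at that time by $n_{t'}\ge1/t$ gives $m_t\le m_{t'}\le Ct^{-1}\log t$.

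For every $\rho>0$ we have $n_t\le C\rho^d+m_t/\rho$. Hence $n_t\le Cm_t^{d/(d+1)}$, and integration gives the upper bound on $\tau_t$.

Next put $N_t=n_te^{5\sigma_t/4}$, and let $N_t^*$ be its running maximum. Since $m\le n$, we have $e^{5\sigma_t/4}\le CtN_t^*$. Also $\sigma_t-\sigma_s\to0$. So (\ref{mass}) gives
$$\dot N_t\le CN_t^*\,(m_s-m_t+t^{-2+3\eta}).$$
The last factor is integrable by (\ref{delay}). Thus $N_t$ is bounded, and $e^{\sigma_t}\le Ct^{4/5}$.

Finally, integrate the first bound in (\ref{low}) against $f_0$ over $|v|\le c/(1+\tau_t)$. Since $f_0(0)>0$,
$$c\,(1+\tau_t)^{-d}e^{-9\sigma_t/8}\le n_t\le Ce^{-5\sigma_t/4}.$$
It follows that $e^{\sigma_t}\le C(1+\tau_t)^{8d}$ and $\dot\tau_t=n_t\ge c(1+\tau_t)^{-10d}$. In particular $\tau_t\to\infty$. \eop

\subsection{Approximate closure}

We now prove a counterpart of (\ref{odelow}). Put $\tilde\nu_t(v)=\min\big(\nu_t(v),t^{-1+\eta/4}\big)$.

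\begin{lemma}\label{lem_up}
For large $t$ and all $v$,
\begin{equation}\label{odeup}
\partial_tu_t\le-\tilde\nu_tu_t+Ct^{-1-\eta/4}u_s+C{\mathcal E}_t .
\end{equation}
\end{lemma}

We first note how such an inequality is integrated. Suppose that (\ref{odeup}) holds on $[T,t]$ with $\tilde\nu_{t'}$ replaced by some $a_{t'}\in[0,(t')^{-1+\eta/4}]$. Then
\begin{equation}\label{gron}
u_t\le Ce^{-\int_T^ta}+C\int_T^te^{-\int_{t'}^ta}\,{\mathcal E}_{t'}\,dt' .
\end{equation}
To see this, put $a=0$ before time $T$ and apply Gronwall's lemma to the running maximum of $u_t\exp(\int_0^ta)$. The delay costs a bounded factor because $\int_s^ta\le1$, and $t^{-1-\eta/4}$ is integrable.

\medskip
\noindent{\bf Proof of Lemma \ref{lem_up}:} Put $\bar s=\bar s(t)=t-t^{1-\eta/10}$, and consider the radial set
$$B=B_t=\{w:\ \nu_{\bar s}(w)\le t^{-1+\eta/2}\}.$$

\smallskip\noindent
{\em Step 1: partners with velocity in $B$ rarely die between $s$ and $t$.} Let $z'$ have its velocity in $B$. If $z'$ dies during $(s,t]$, it touches a particle $y\in\omega$ which was alive at time $s$. Removing $y$ does not affect the other particles before time $s$. The Mecke formula therefore gives
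$$\E\big[A_s(z)(A_s-A_t)(z')\big]\le\int_s^t\E\big[A_s(z)A_s(z')\Lambda_{\bar s,t'}(z')\big]\,dt' .$$
Here $t'-\bar s\ge\frac12t^{1-\eta/10}$. As $d\ge4$, Lemma \ref{lem_haz}(iii) bounds the fluctuation of $\Lambda_{\bar s,t'}(z')$ in every $L^p$ by $C_pt^{-1+3\eta/10}$. Thus $\Lambda_{\bar s,t'}(z')\le2t^{-1+\eta/2}$ except with probability $O(t^{-\infty})$. Integrating over $z'$, we obtain
\begin{align*}
-\partial_tu_t\ge\E\big[A_t\Lambda^B_{t,t}\big]
&\ge\E\big[A_t\Lambda^B_{s,t}\big]-2t^{-\eta/2}\,\E\big[A_s\Lambda^B_{s,t}\big]-O(t^{-\infty})\\
&\ge\nu_s^B\,\big(u_t-2t^{-\eta/2}u_s\big)-C{\mathcal E}_t .
\end{align*}
Since also $-\partial_tu_t\ge0$, we may replace $\nu_s^B$ by any smaller nonnegative number. So (\ref{odeup}) holds with $\tilde\nu_t$ replaced by any $a_t$ such that
\begin{equation}\label{adm}
0\le a_t\le\min\big(\nu_s^B(v),t^{-1+\eta/4}\big).
\end{equation}

\smallskip\noindent
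{\em Step 2: fast particles are rare.} Let $H_t=\{|v|\le1:\ \nu_t(v)>\frac12t^{-1+\eta/2}\}$. We claim that
\begin{equation}\label{fast}
\int_{H_t}f_t\le Ct^{-2+3\eta}.
\end{equation}
Let $v\in H_t$. By (\ref{elem}) and the bound on $m_t$, we have $|v|n_t\ge\frac14t^{-1+\eta/2}$. In particular $n_t\ge1/t$. Call $t'\in[t/2,t]$ {\em good} if $n_{\bar s(t')}\le2n_{t'}$. Since $\log n$ varies by $O(\log t)$, the other times have measure $O(t^{1-\eta/10}\log t)$.

Let $t'$ be good. Every $w\notin B_{t'}$ satisfies $|w|n_{\bar s(t')}\ge\frac12t^{-1+\eta/2}$. By Markov's inequality, the mass of $f_{s(t')}$ outside $B_{t'}$ is at most $Ct^{-\eta/2}(\log t)\,n_{t'}$. Jensen's inequality on the radial set $B_{t'}$ then gives
$$\nu^{B_{t'}}_{s(t')}(v)\ge\tfrac12|v|n_{t'}\ge\tfrac18t^{-1+\eta/2}.$$
We may therefore take $a_{t'}=t^{-1+\eta/4}$ at good times and $a_{t'}=0$ otherwise. By (\ref{gron}),
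$$u_t(v)\le C\exp\big(-t^{\eta/4}/4\big)+C\int_{t/2}^t{\mathcal E}_{t'}(v)\,dt'.$$
Integrating against $f_0$ and using (\ref{err}) proves (\ref{fast}).

\smallskip\noindent
{\em Step 3.} In the unit ball, the complement of $B_t$ is contained in $H_{\bar s}$. Since $f_s\le f_{\bar s}$, (\ref{fast}) gives $\nu_s^B\ge\nu_t-Ct^{-2+3\eta}$. The largest choice in (\ref{adm}) is then at least $\tilde\nu_t-Ct^{-2+3\eta}$. As $u_t\le u_s$, this proves (\ref{odeup}). \eop

\subsection{Proof of Theorem \ref{thm_part}}

We check (\ref{hyp}) with $D=d$ and a power rate. Fix a large $t_0$, and put
$$q_t=e^{\sigma_t}u_t,\qquad\bar{\mathcal E}_t=e^{\sigma_t}{\mathcal E}_t .$$
By (\ref{err}) and Lemma \ref{lem_apriori},
\begin{equation}\label{errbar}
\sup_v\bar{\mathcal E}_t\le Ct^{-1.17},\qquad\int f_0\,\bar{\mathcal E}_t\le Ct^{-2.17}.
\end{equation}
For $t\ge t_0$ we have $\tilde\nu_t\ge m_t$, and (\ref{gron}) gives
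\begin{equation}\label{qup}
q_t\le Ce^{-\int_{t_0}^t(\tilde\nu-m)}+C\int_{t_0}^te^{-\int_{t'}^t(\tilde\nu-m)}\,\bar{\mathcal E}_{t'}\,dt' .
\end{equation}
In particular $q$ is bounded.

Let $\alpha=\eta/(16d)$ and $b=\alpha/(2d+2)$. Fix a large time $t$ and write $\tau=\tau_t$. We call $v$ {\em slow} if $|v|\le\tau^{b-1}$.

\medskip\noindent
{\em Slow velocities.} For $t_0\le t'\le t$ we have $t'n_{t'}\le\tau_{t'}\le t'$. A slow $v$ therefore satisfies
$$\nu_{t'}(v)\le m_{t'}+\tau_{t'}^b/t'\le(t')^{-1+\eta/4},$$
so that $\tilde\nu_{t'}(v)=\nu_{t'}(v)$. By (\ref{odelow}), (\ref{odeup}), (\ref{errbar}) and the boundedness of $q$,
$$\big|\partial_{t'}q_{t'}+(\nu_{t'}-m_{t'})q_{t'}\big|\le C(t')^{-1-\eta/4}+C\big(\nu_{s(t')}-\nu_{t'}\big).$$
Integrating with the help of (\ref{delay}), we find for $2t_0\le T\le t$
\begin{equation}\label{qT}
\big|q_t(v)-q_T(v)\,e^{W_T(v)-W_t(v)}\big|\le CT^{-\eta/4}.
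\end{equation}
The velocity $v=0$ is always slow. So $q_t(0)$ has a limit $h$, and $|q_T(0)-h|\le CT^{-\eta/4}$.

This limit is positive. Indeed, (\ref{odelow}) gives $\partial_tq_t(0)\ge-(m_s-m_t)q_t(0)-\bar{\mathcal E}_t(0)$. By (\ref{delay}) and (\ref{errbar}),
$$h\ge\tfrac12q_T(0)-CT^{-0.17}$$
for large $T$. On the other hand, Lemmas \ref{lem_low} and \ref{lem_apriori} give $q_T(0)\ge ce^{-\sigma_T/8}\ge cT^{-0.1}$. Taking $T$ large shows that $h>0$.

Now choose $T=\tau^{1/(4d)}$ in (\ref{qT}). The second bound in (\ref{low}) gives $|q_T(v)-q_T(0)|\le CT(|v|T^d+e^{-T})$. Also $0\le W_T(v)\le|v|T$ and $|f_0(v)-f_0(0)|\le C|v|$. Hence the remainder
$${\mathcal R}_t(v)=e^{\sigma_t}f_t(v)-hf_0(0)\,e^{-W_t(v)}$$
satisfies
\begin{equation}\label{Rslow}
|{\mathcal R}_t(v)|\le C\tau^{-\alpha}\qquad\text{for }|v|\le\tau^{b-1}.
\end{equation}

\medskip\noindent
{\em Other velocities.} Define $t_1$ by $\tau_{t_1}=\tau/2$. The function $\tilde\nu$ is nondecreasing in $|v|$ and equals $\nu$ at speed $\tau^{b-1}$. For $|v|>\tau^{b-1}$, (\ref{elem}) and $\sigma_t\le C\log\tau$ thus give
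$$\int_{t_1}^t(\tilde\nu-m)\ge\tfrac12\tau^b-\sigma_t\ge\tfrac14\tau^b .$$
By (\ref{qup}) and (\ref{errbar}),
$$e^{\sigma_t}\int_{|v|>\tau^{b-1}}f_t\le Ce^{-\tau^b/4}+Ct_1^{-1.17}\le C\tau^{-d-3/2}.$$
The last step uses $(\tau/2)^{d+1}\le Ct_1\log^dt_1$ and $d\ge4$. On all of $\R^d$ we have $W_t(v)\ge\tau|v|-\sigma_t$. So the integral of $(1+\tau|v|)e^{-W_t}$ over $|v|>\tau^{b-1}$ is $O(\tau^{-\infty})$. Combining these bounds with (\ref{Rslow}), we get
\begin{equation}\label{Rall}
\int_{\R^d}(1+\tau|v|)\,|{\mathcal R}_t(v)|\,dv\le C\tau^{-d}\big(\tau^{-\alpha+(d+1)b}+\tau^{-1/2}\big)\le C\tau^{-d-\alpha/2}.
\end{equation}

\medskip\noindent
{\em End of the proof.} Since $W_t(v)\le\tau|v|$, the denominator in (\ref{hyp}) is at least a constant times $\min(\rho,1/\tau)^{d+j}$. We use (\ref{Rslow}) for $\rho\le1/\tau$ and (\ref{Rall}) for larger $\rho$. This proves (\ref{hyp}) with $c=hf_0(0)\,|{\mathbb S}^{d-1}|$ and $\delta(\tau)=C(1+\tau)^{-\alpha/2}$. Proposition \ref{prop_crit} gives all the assertions except (\ref{exact}).

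For (\ref{exact}), note that (\ref{odelow}) bounds the negative part of $\partial_tf_t+\nu_tf_t$ by $(\nu_s-\nu_t)f_t+f_0{\mathcal E}_t$, while (\ref{mass}) bounds its integral from above. Therefore
$$\|\partial_tf_t+\nu_tf_t\|_{L^1}\le C\big(n_s(m_s-m_t)+m_s(n_s-n_t)+t^{-3+3\eta}\big).$$
We have shown that $t^\xi n_t$ and $tm_t$ have finite positive limits, and $s/t\to1$. The right side is thus $o(n_tm_t)$, whereas $\|\nu_tf_t\|_{L^1}\ge n_tm_t$. \eop

\begin{remark}
The pointwise covariance bound of Lemma \ref{lem_haz}(ii) is at best of order $t^{2-d}$. It has to be small compared with $\nu_tu_t$, which is of order $t^{-1}u_t$ at the relevant velocities. This fails for $d\le3$. The assumption $d\ge4$ also enters Lemmas \ref{lem_low}, \ref{lem_apriori} and \ref{lem_up}.
\end{remark}

\section{Conclusion}\label{sec_conc}

For the Boltzmann equation of pure annihilation, we have found one attracting isotropic profile for each power behavior of the datum at zero velocity. The decay exponent is determined by the fixed point of an explicit monotone contraction. For $d\ge4$, the deterministic particle system has the same asymptotics at every initial density. Three questions are not treated here: the particle system in dimensions $2$ and $3$, particle data with unbounded speeds or with $D\ne d$, and anisotropic data, to which our comparison principle does not apply.

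\begin{thebibliography}{99}

\bibitem{ABL} R. Alonso, V. Bagland, B. Lods, Convergence to self-similarity for ballistic annihilation dynamics, arXiv:1804.06192.

\bibitem{BL1} V. Bagland, B. Lods, Existence of self-similar profile for a kinetic annihilation model, arXiv:1209.3379.

\bibitem{BL2} V. Bagland, B. Lods, Uniqueness of the self-similar profile for a kinetic annihilation model, arXiv:1406.7307.

\bibitem{BRL} E. Ben-Naim, S. Redner, F. Leyvraz, Decay kinetics of ballistic annihilation, Phys. Rev. Lett. 70 (1993), 1890.

\bibitem{BK} J. van den Berg, H. Kesten, Asymptotic density in a coalescing random walk model, Ann. Probab. 28 (2000), 303--352.

\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{EF} Y. Elskens, H. L. Frisch, Annihilation kinetics in the one-dimensional ideal gas, Phys. Rev. A 31 (1985), 3812.

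\bibitem{HM} O. H\"aggstr\"om, R. Meester, Nearest neighbor and hard sphere models in continuum percolation, Random Structures Algorithms 9 (1996), 295--315.

\bibitem{HST} J. Haslegrave, V. Sidoravicius, L. Tournier, Three-speed ballistic annihilation: phase transition and universality, Selecta Math. 27 (2021).

\bibitem{KVV} R. Karp, U. Vazirani, V. Vazirani, An optimal algorithm for on-line bipartite matching, Proc. STOC 1990.

\bibitem{KS} P. L. Krapivsky, C. Sire, Ballistic annihilation with continuous isotropic initial velocity distribution, Phys. Rev. Lett. 86 (2001), 2494.

\bibitem{La} O. E. Lanford, Time evolution of large classical systems, Lecture Notes in Physics 38, Springer, 1975, 1--111.

\bibitem{LP} G. Last, M. Penrose, {\em Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{LNP} B. Lods, A. Nota, F. Pezzotti, A Kac model for kinetic annihilation, arXiv:1904.03447.

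\bibitem{MT} K. Matthies, F. Theil, Validity and failure of the Boltzmann approximation of kinetic annihilation, J. Nonlinear Sci. 20 (2010), 1--46.

\bibitem{PTD} J. Piasecki, E. Trizac, M. Droz, Dynamics of ballistic annihilation, Phys. Rev. E 66 (2002), 066111.

\bibitem{Th} A. C. Thompson, On certain contraction mappings in a partially ordered vector space, Proc. Amer. Math. Soc. 14 (1963), 438--443.

\bibitem{Tr} E. Trizac, Kinetics and scaling in ballistic annihilation, Phys. Rev. Lett. 88 (2002), 160601.

\bibitem{YYI} Y. Yoshida, M. Yamamoto, H. Ito, An improved constant-time approximation algorithm for maximum matchings, Proc. STOC 2009.

\end{thebibliography}

\end{document}
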